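\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{cor}[thrm]{Corollary}
\newtheorem{dfn}[thrm]{Definition}
\newtheorem{rmrk}[thrm]{Remark}
\newtheorem{conv}[thrm]{Convention}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\begin{abstract}
We construct infinitely many simply connected, complete, asymptotically locally Euclidean (ALE) eight-manifolds whose holonomy group is exactly $Spin(7)$. Each of them is asymptotic to the flat cone over a quaternionic contact Einstein space form $S^7/\Gamma$; in the first example $\Gamma$ has order $80$. To our knowledge these are the first Ricci-flat ALE manifolds, in any dimension, which are not locally K\"ahler. It follows that the special holonomy groups of simply connected non-flat Ricci-flat ALE manifolds are precisely $SU(d)$, $d\geq2$, and $Spin(7)$.
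\end{abstract}

\title[ALE metrics with holonomy $Spin(7)$]{Asymptotically locally Euclidean metrics with holonomy $Spin(7)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

Ricci-flat \emph{asymptotically locally Euclidean} (ALE) manifolds describe how Einstein metrics develop isolated orbifold singularities \cite{BKN}, and they are the basic pieces in gluing constructions of compact manifolds with special holonomy \cite{Jbook}. Such a manifold is complete and approaches at infinity a flat cone $\R^d/\Gamma$, where the finite group $\Gamma$ acts freely on the unit sphere. The known examples come from complex geometry. They are the metrics of Calabi \cite{Cal}, the hyperK\"ahler four-manifolds of Kronheimer \cite{Kr}, the metrics with holonomy $SU(d)$ on crepant resolutions of $\C^d/\Gamma$ \cite{Jale}, and finite quotients of these. The quotients include Joyce's ALE $Spin(7)$-manifolds \cite{Jnew}, whose holonomy is $\Z_2\ltimes SU(4)$. In dimension four, Bando, Kasue and Nakajima \cite{BKN} asked whether every simply connected Ricci-flat ALE manifold is hyperK\"ahler. In higher dimensions no simply connected non-K\"ahler example seems to have been known. Among the special groups in Berger's list, the only one which could produce such an example is $Spin(7)$.

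The first complete metric with holonomy $Spin(7)$ is due to Bryant and Salamon \cite{BrS}. In \cite{AFISUV} it appears as one member of a general family: a seven dimensional quaternionic contact (qc) Einstein manifold of constant qc scalar curvature $S$ evolves into an explicit metric with holonomy in $Spin(7)$. For $S\leq0$ these metrics are incomplete. For $S>0$ they are asymptotic to the cone over the squashed 3-Sasakian metric, which is curved even when one starts from the round sphere. Further complete examples have asymptotically locally conical ends \cite{CGLP,Fos}, cylindrical ends \cite{Kov}, or conical ends whose cone already has holonomy $Spin(7)$ \cite{Leh}. Joyce's quasi-ALE $Spin(7)$-manifolds \cite{Jbook} are modelled on flat cones with non-isolated singularities. None of these is an ALE manifold with holonomy $Spin(7)$.

The main purpose of this paper is to show that such manifolds exist. In Theorem~\ref{main} we construct, for every odd $k\geq3$, a simply connected ALE manifold $M_k$ with holonomy equal to $Spin(7)$. Its group at infinity $\Gamma_k$ has order $2(1+k+k^2+k^3)$, and its second Betti number is $(k^2-1)(k+3)/12$. The link $S^7/\Gamma_k$ is a quotient of the standard qc Einstein sphere. Thus infinitely many qc Einstein manifolds bound a complete $Spin(7)$-holonomy metric without any squashing. As a consequence we determine all special holonomy groups of simply connected Ricci-flat ALE manifolds (Corollary~\ref{list}).

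The proof rests on an idea which Joyce \cite{Jnew} introduced for compact manifolds. A certain singularity $\R^8/\Gamma_1$, with $\Gamma_1$ the quaternion group, has two resolutions, adapted to different complex structures. If it occurs in the quotient of a Calabi-Yau orbifold by an antiholomorphic involution, then one of the two resolutions destroys the complex structure. What was missing in the ALE setting is a suitable orbifold, and providing one is the main new step. We show that the cyclic singularities with weights $(k^3,k^2,k,1)$ have a projective crepant partial resolution with a single singular point $\C^4/\Z_4$, and that this point is the only fixed point of an antiholomorphic involution (Proposition~\ref{triang} and Theorem~\ref{orbifold}). Full crepant resolutions of this series of singularities were studied in \cite{DHZ}. We also give a short proof of a version of Joyce's perturbation theorem \cite{J96} which is valid on complete manifolds and needs no weighted spaces (Theorem~\ref{perturb}).

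Unlike the metrics of \cite{AFISUV}, ours are not given by explicit formulas. We do not settle the four dimensional question of \cite{BKN}, nor the existence of Ricci-flat ALE metrics with generic holonomy.

\begin{conv}
\hfill\break\vspace{-15pt}
\begin{enumerate}
\item[a)] $k$ is an odd positive integer, $n=k-1$, and $m=1+k+k^2+k^3$;
\item[b)] The coordinates $z_j$ of $\C^4=\R^8$ and $x_j$ of $\R^4$ are indexed by $j\in\Z_4=\{0,1,2,3\}$;
\item[c)] $r$ is the Euclidean distance to the origin, and $\partial^l$ denotes Euclidean derivatives of order $l$. Estimates involving $l$ hold for every $l\geq0$;
\item[d)] $[y_1,\dots,y_l]$ is the convex hull of $y_1,\dots,y_l$. Volumes of lattice polytopes are normalized so that a unimodular simplex has volume one.
\end{enumerate}
\end{conv}

\section{$Spin(7)$-structures and ALE manifolds}

This section fixes the notation and collects the results which we take from the literature. The general reference is \cite{Jbook}.

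\subsection{$Spin(7)$-structures}
On $\C^4$ let
\begin{equation}\label{flat}
\omega_0=\frac i2\sum_j dz_j\wedge d\bar z_j,\qquad
\Omega_0=dz_0\wedge dz_1\wedge dz_2\wedge dz_3,\qquad
\Phi_0=\frac12\omega_0^2+\re\Omega_0 .
\end{equation}
The stabilizer of $\Phi_0$ is $Spin(7)\subset SO(8)$. A \emph{$Spin(7)$-structure} on an eight-manifold is a four form $\Phi$ which is linearly equivalent to $\Phi_0$ at each point. It determines a metric $g$ and an orientation for which $\Phi$ is self-dual. If $d\Phi=0$, then $\Phi$ is parallel \cite{Fer}. In this case the structure is called \emph{torsion-free}, the metric is Ricci-flat and its holonomy lies in $Spin(7)$.

Two forms split as $\Lambda^2=\Lambda^2_7\oplus\Lambda^2_{21}$, and the positive spinor bundle is $\R\oplus\Lambda^2_7$. For $\Phi_0$, the space $\Lambda^2_7$ is the sum of $\R\omega_0$ and a six dimensional space of real forms of type $(2,0)+(0,2)$.

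The map $A\mapsto A\cdot\Phi$ is an isomorphism from the trace-free symmetric endomorphisms onto the anti-self-dual four forms $\Lambda^4_-$. For $\eta=A\cdot\Phi\in\Lambda^4_-$ we put
\begin{equation}\label{theta}
\Theta(\eta)=e^A\cdot\Phi=\Phi+\eta+F(\eta).
\end{equation}
Then $\Theta(\eta)$ is again a $Spin(7)$-structure. At each point $F$ is given by one fixed smooth $Spin(7)$-equivariant map, which vanishes to second order at $\eta=0$.

\subsection{ALE manifolds}

\begin{dfn}
Let $\Gamma\subset Spin(7)$ be a finite group acting freely on $S^7$. A manifold, or an orbifold with finitely many singular points, with a torsion-free $Spin(7)$-structure $\Phi$ is \emph{ALE of order $\tau>0$ with group $\Gamma$} if the complement of a compact set is identified with $\{r>r_0\}/\Gamma$ in such a way that $\partial^l(\Phi-\Phi_0)=O(r^{-\tau-l})$.
\end{dfn}

A Riemannian ALE manifold is defined in the same way, with the metric in place of $\Phi$. ALE metrics are complete. We shall recognize the holonomy group by the next lemma.

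\begin{lemma}\label{criterion}
Let $(M,\Phi)$ be a simply connected ALE $Spin(7)$-manifold with group $\Gamma\neq1$. If $\Gamma$ fixes no non-zero element of $\Lambda^2_7$, then the holonomy group of $M$ is $Spin(7)$.
\end{lemma}
\begin{proof}
A parallel tensor on $M$ lifts to a $\Gamma$-invariant tensor on $\{r>r_0\}$ whose Euclidean derivative is $O(r^{-1-\tau})$. It therefore converges at infinity to a constant $\Gamma$-invariant tensor of the same norm. Hence $M$ has no non-zero parallel vector field and no non-zero parallel section of $\Lambda^2_7$. By the theorems of de Rham and Berger, the first fact leaves only the groups $SU(2)\times SU(2)$, $Sp(2)$, $SU(4)$ and $Spin(7)$. The first three of them fix at least two independent positive spinors \cite{Wang}, and so a non-zero element of $\Lambda^2_7$.
\end{proof}

We also need the solution of the Calabi conjecture in the ALE setting.

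\begin{thrm}\label{calabi}\cite{Jale,Jbook}
Let $G\subset SU(4)$ be a finite group acting freely on $S^7$, and let $X\to\C^4/G$ be a crepant partial resolution which is an orbifold with finitely many singular points. Let $\Omega$ be the holomorphic volume form extending $\Omega_0$, and let $\omega_1$ be an orbifold K\"ahler form on $X$ equal to $\omega_0$ outside a compact set. Then there is a unique smooth real function $u$ with $\partial^lu=O(r^{-6-l})$ such that $\omega=\omega_1+i\partial\bar\partial u$ is K\"ahler and $\omega^4=\frac32\Omega\wedge\bar\Omega$.
\end{thrm}

Joyce states the theorem for smooth $X$. His proof holds without change in the presence of finitely many orbifold points, the local estimates being made in uniformizing charts. Treatments of the orbifold case, for more general ends, are in \cite{CDR,Faulk}.

The form $\Phi=\frac12\omega^2+\re\Omega$ is then a torsion-free $Spin(7)$-structure on $X$. On the end we have $\Phi-\Phi_0=\frac12 i\partial\bar\partial u\wedge(\omega+\omega_0)$, so that
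\begin{equation}\label{tail}
\Phi=\Phi_0+d\beta,\qquad \partial^l\beta=O(r^{-7-l}).
\end{equation}

\section{Examples of ALE $Spin(7)$-orbifolds}

In this section we describe the two pieces which will be glued together. The first is a manifold found by Joyce. The second is a family of orbifolds with one singular point.

\subsection{The groups at infinity}
Let $\zeta=e^{2\pi i/m}$, and let $\Gamma_k$ be the group generated by
\begin{equation}\label{gens}
\gamma(z)=(\zeta^{k^3}z_0,\ \zeta^{k^2}z_1,\ \zeta^{k}z_2,\ \zeta z_3),\qquad
\sigma(z)=(\bar z_2,\ \bar z_3,\ -\bar z_0,\ -\bar z_1).
\end{equation}
We have $\gamma\in SU(4)$, $\sigma^*\omega_0=-\omega_0$ and $\sigma^*\Omega_0=\bar\Omega_0$. Hence $\Gamma_k\subset Spin(7)$. Since $k^4\equiv1\pmod m$,
\[
\sigma^2=-1=\gamma^{m/2},\qquad \sigma\gamma\sigma^{-1}=\gamma^{-k^2},
\]
so $\Gamma_k$ has order $2m$. We write $\Z_m$ for the subgroup generated by $\gamma$.

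\begin{lemma}\label{groups}
For every odd $k\geq1$ the following hold.
\begin{itemize}
\item[a)] $\Gamma_k$ acts freely on $S^7$.
\item[b)] $\Gamma_k$ fixes no non-zero element of $\Lambda^2_7$.
\item[c)] $\Gamma_k$ is conjugate in $O(8)$ to a subgroup of $Sp(2)Sp(1)$. Consequently, the standard qc Einstein structure of the sphere descends to $S^7/\Gamma_k$.
\end{itemize}
\end{lemma}
\begin{proof}
The group $\Z_m$ acts freely because $k$ is prime to $m$. Furthermore $(\gamma^l\sigma)^2=\gamma^{l(1-k^2)+m/2}$. The largest power of two dividing $m=(k+1)(k^2+1)$ divides $k^2-1$ but does not divide $m/2$. So this square is a non-trivial element of $\Z_m$, which proves a).

The sum of any two of the four exponents in $\gamma$ lies strictly between $0$ and $m$. Thus $\gamma$ fixes no non-zero form of type $(2,0)$, and its fixed space in $\Lambda^2_7$ is $\R\omega_0$. Since $\sigma$ reverses $\omega_0$, we obtain b).

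For c), consider the flat hyperK\"ahler triple
\[
\omega_1'=\frac i2\sum_j(-1)^jdz_j\wedge d\bar z_j,\qquad
\omega_2'+i\omega_3'=dz_0\wedge dz_2+d\bar z_1\wedge d\bar z_3 .
\]
The map $\gamma$ fixes $\omega_1'$ and multiplies $\omega_2'+i\omega_3'$ by $\zeta^{k^3+k}=\zeta^{-k^2-1}$. The map $\sigma$ fixes $\omega_2'$ and reverses $\omega_1'$ and $\omega_3'$. Both therefore rotate the triple.
\end{proof}

For $k=1$ the map $\gamma$ is the complex structure $I$ of $\C^4$. With $J=\sigma$ and $K=IJ$, the group $\Gamma_1$ is the quaternion group $\{\pm1,\pm I,\pm J,\pm K\}$. The following symmetry is the source of the two resolutions in \cite{Jnew}.

\begin{lemma}\label{twist}
The map $h=(1+J)/\sqrt2$ lies in $Spin(7)$, normalizes $\Gamma_1$, and conjugates the subgroup $\langle I\rangle$ to $\langle K\rangle$.
\end{lemma}
\begin{proof}
The K\"ahler forms of $J$ and $K$ satisfy $\omega_J+i\omega_K=-(dz_0\wedge dz_2+dz_1\wedge dz_3)$. The square of this form is $-2\Omega_0$, so
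\[
2\Phi_0=\omega_I^2+\omega_K^2-\omega_J^2 .
\]
The orthogonal map $h$ commutes with $J$ and rotates the plane spanned by $I$ and $K$ through a right angle. All three claims follow.
\end{proof}

\subsection{Example 0: the quotient of Calabi's metric}\label{ex0}
Let $X_1=\mathcal O_{\mathbb{CP}^3}(-4)$ be the blow-up of $\C^4/\Z_4$ at the origin, with Calabi's $U(4)$-invariant metric \cite{Cal}. The map $\sigma$ induces an isometric antiholomorphic involution of $X_1$. It has no fixed point on $\mathbb{CP}^3$, because an antilinear map with square $-1$ has no invariant complex line. Hence
\[
Y_1=X_1/\sigma
\]
is a smooth ALE $Spin(7)$-manifold with group $\Gamma_1$, and \eqref{tail} holds on its end \cite{Jnew}. Since $X_1$ is simply connected, the end induces an isomorphism $\pi_1(Y_1)=\Gamma_1/\langle I\rangle$. We also have $\chi(Y_1)=2$ and $b_2(Y_1)=0$, as $\sigma$ reverses the generator of $H^2(X_1)$.

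\subsection{A triangulation}
From now on $k\geq3$, so $n$ is even and positive. Let $e_j$ be the standard basis of $\Z^4$, and put
\[
N=\Big\{x\in\Z^4:\ n\ \text{divides}\ \sum x_j\Big\},\qquad v_j=ke_j-e_{j+1},\qquad
\Delta=[v_0,v_1,v_2,v_3].
\]
The tetrahedron $\Delta$ lies in the hyperplane $\sum x_j=n$, which we equip with the lattice of its integer points. The $v_j$ have determinant $k^4-1=mn$, so $\Delta$ has volume $m$. The barycentric coordinates of $\Delta$ are $d_j/m$, where
\begin{equation}\label{bary}
d_j(x)=\frac1n\big(k^3x_j+k^2x_{j-1}+kx_{j-2}+x_{j-3}\big).
\end{equation}
On $\Delta$ we have $x_j\geq-1$, with equality only at $v_{j-1}$. Together with \eqref{bary}, this shows that the lattice points of $\Delta$ are its vertices and all the lattice points with non-negative coordinates.

The involution $s(x_0,x_1,x_2,x_3)=(x_2,x_3,x_0,x_1)$ sends $v_j$ to $v_{j+2}$. We write $y'$ for $s(y)$, and we set
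\[
c=(0,1,n-1,0),\qquad \delta=[v_0,c,v_2,c'],\qquad o=\tfrac14(v_0+c+v_2+c')=(\tfrac n2,0,\tfrac n2,0).
\]
By \eqref{bary},
\begin{equation}\label{dc}
d(c)=(n,\ k^2+k+2,\ k^2n,\ kn),\qquad d(c')=(k^2n,\ kn,\ n,\ k^2+k+2).
\end{equation}
It follows that
\begin{equation}\label{detdelta}
\frac{\det(v_0,c,v_2,c')}{\det(v_0,v_1,v_2,v_3)}=\frac{(k^2+k+2)^2-k^2n^2}{m^2}=\frac4m .
\end{equation}
So $\delta$ has volume $4$ and its barycenter $o$ is a lattice point. The quotient of $N$ by the span of the vertices of $\delta$ is therefore cyclic of order four, generated by $o$. In particular, the only lattice points of $\delta$ are $o$ and the vertices.

A subdivision of $\Delta$ is \emph{regular} if its cells are the domains of linearity of a convex piecewise affine function.

\begin{prop}\label{triang}
There is an $s$-invariant regular triangulation of $\Delta$ in which $\delta$ is a simplex, all other tetrahedra are unimodular, and the vertices are all the lattice points of $\Delta$ except $o$.
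\end{prop}
\begin{proof}
Suppose that we have a regular subdivision, and heights on a finite set containing its vertices. Subdividing each cell by the lower convex hull of the heights in that cell gives another regular subdivision \cite[Section 2.3]{DRS}. We apply this five times, always with $s$-invariant heights. To \emph{lower} some points means to give them height $-1$ and to give the existing vertices height $0$.

Call a lattice tetrahedron \emph{thin} if some integral affine function vanishes at three of its vertices and equals $\pm1$ at the fourth. A triangulation of a thin tetrahedron which uses all its lattice points is the cone over a unimodular triangulation of the base, and so it is unimodular.

\smallskip
\emph{Step 1.} Lower $c$ and $c'$. The affine functions lying below the heights are the functions $-\sum\alpha_jd_j$ with
\[
\alpha_j\geq0,\qquad \alpha\cdot d(c)\geq1,\qquad \alpha\cdot d(c')\geq1,
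\]
and the cells correspond to the vertices of this polyhedron. By \eqref{dc}, the signs of $d(c)-d(c')$ are $(-,+,+,-)$. So there are four vertices with one non-zero $\alpha_j$, and four with two non-zero entries, one index being in $\{0,3\}$ and the other in $\{1,2\}$. The cells are $\delta$, the tetrahedron $W=[c,v_1,c',v_3]$, the tetrahedra
\[
[v_0,v_1,c,v_2],\qquad [v_0,v_1,c,c'],\qquad [v_1,v_2,c,v_3],
\]
and the images of the last three under $s$. These three are thin, by the functions $x_3$, $x_3$ and $x_0$. By \eqref{dc}, the volume of $W$ is $n^2(k^4-1)/m=n^3$.

\smallskip
\emph{Step 2.} The edge $[c,v_1]$ has lattice length $n$, and $p=(0,n,0,0)$ is its lattice point next to $v_1$. Lower $p$ and $p'$. Then $W$ splits into
\[
W_0=[c,p,c',p'],\qquad [c,p,p',v_3],\qquad [c',p',p,v_1],\qquad [p,p',v_1,v_3].
\]
The last three are thin, by $x_0$, $x_2$ and $x_0$. The last one has volume $n$, and $W_0$ has volume $n(n-1)^2$. If $n=2$, then $W_0$ is also thin, by $x_0$, and we omit Step 3.

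\smallskip
\emph{Step 3.} Let $n\geq4$. We have
\[
W_0=\{0\leq x_0\leq(n-1)x_3,\ \ 0\leq x_2\leq(n-1)x_1\}.
\]
It contains $a=(n-2,1,0,1)$ and $q=(0,n-1,0,1)$. Lower $a,a',q,q'$. Each function in the following table equals the height at the vertices of the indicated cell, and is strictly smaller than the height at the remaining points among $c,c',p,p',a,a',q,q'$.
\[
\begin{array}{l|l|l}
\text{function}&\text{cell}&\text{volume}\\ \hline
-1&W_1=[a,a',q,q']&(n-2)^3\\
-x_3&P=[c,p,a,a',q]&(n-2)(2n-3)\\
x_0-(n-1)x_3&[c,p,c',a]&n-1\\
1-x_1-x_3&[a,a',c,c']&n-2
\end{array}
\]
The cells in the second and third rows have distinct images under $s$. The six volumes add up to $n(n-1)^2$, so these are all the cells in $W_0$. The cells in the last two rows are thin, by $x_0-(n-1)x_3$ and $x_1-1$. The cell $W_1=\{x_0,x_2\geq0,\ x_1,x_3\geq1\}$ is a dilated standard simplex. The cell $P$ is the convex hull of the segment $[c,p]\subset\{x_3=0\}$ and the face $W_1\cap\{x_3=1\}$.

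\smallskip
\emph{Step 4.} Give every lattice point $x\neq o$ of $\Delta$ the height $\sum x_j^2$. By strict convexity, all these points become vertices. The cell $\delta$ has not been affected by Steps 2--4. The cell $W_1$ is cut by the hyperplanes $x_j\in\Z$ into unimodular tetrahedra and translates of the octahedron with vertices $e_j+e_l$, $j\neq l$.

\smallskip
\emph{Step 5.} Give the vertices generic $s$-invariant heights. The result is a triangulation unless the vertices of some cell of Step 4 satisfy a minimal affine relation $\sum\mu_yy=0$ with $\mu_{y'}=-\mu_y$ for all $y$. Indeed, every other relation is violated by generic invariant heights.

Such a relation would be supported in an $s$-invariant face. The barycenter of that face lies on the axis of $s$. The part of the axis in $\Delta$ is covered by
\[
\delta,\qquad [a,a',c,c'],\qquad W_1,\qquad [p,p',v_1,v_3],
\]
where $W_0$ replaces the two middle cells if $n=2$. So the face lies in one of these. Apart from $\delta$ and $W_1$, each of them has volume equal to the lattice length of its edge $[a,a']$ or $[p,p']$, and was already triangulated in Step 4. In an octahedron of $W_1$, a minimal relation says that two diagonals have the same midpoint. It would change sign under $s$ only if $s$ exchanged these diagonals. But $s$ preserves each of the three diagonals of an invariant octahedron. Hence we obtain a triangulation.

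\smallskip
It remains to check that its tetrahedra other than $\delta$ are unimodular. This is clear inside the thin tetrahedra. It holds inside $W_1$ because any four affinely independent vertices of the octahedron span volume one. A tetrahedron in $P$ is of one of two kinds. It may be the cone from a point of $[c,p]$ over a unimodular triangle in $\{x_3=1\}$. Or it is the join of a unit segment of $[c,p]$, with direction $e_1-e_2$, and an edge in $\{x_3=1\}$ with direction $e_0-e_1$ or $e_0-e_2$. Both kinds have volume one. The same holds in $s(P)$.
\end{proof}

\subsection{Example 1: orbifolds with one singular point}

\begin{thrm}\label{orbifold}
For every odd $k\geq3$ there is an ALE $Spin(7)$-orbifold $(Y_k,\Phi)$ of order $8$ with group $\Gamma_k$ which has the following properties.
\begin{itemize}
\item[a)] $Y_k$ has exactly one singular point. There is a uniformizing chart at this point, with group $\Gamma_1$, in which $\Phi=\Phi_0$ at the origin.
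\item[b)] The regular part $Y_k^*$ has fundamental group $\Z_2$, and the link of the singular point induces an isomorphism $\pi_1(Y_k^*)=\Gamma_1/\langle I\rangle$.
\item[c)] $\chi(Y_k^*)=(m-4)/2$ and $b_2(Y_k^*)=(k^2-1)(k+3)/12$.
\end{itemize}
\end{thrm}
\begin{proof}
We use standard toric geometry \cite{CLS}. Let $T=N\otimes\C^*$, and write $t^y\in T$ for $y\otimes t$. If $(w_0,\dots,w_3)$ are the vertices of a lattice tetrahedron in $\Delta$, then $z\mapsto\prod z_j^{w_j}$ identifies the affine toric variety of the cone over it with the quotient of $\C^4$ by $N/\langle w_0,\dots,w_3\rangle$. The point $ne_0$ has barycentric coordinates $(k^3,k^2,k,1)/m$. Hence the cone over $\Delta$ gives $\C^4/\Z_m$, with the action \eqref{gens}.

Let $X$ be the toric variety of the fan over the triangulation of Proposition~\ref{triang}. The map $X\to\C^4/\Z_m$ is crepant, since all rays are generated by lattice points of $\Delta$. It is projective, since the triangulation is regular. It is an isomorphism away from the origin, since the proper faces of $\Delta$ are not subdivided. The variety $X$ is smooth except at one point, where the chart of $\delta$ is $\C^4/\langle I\rangle$.

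\emph{The involution.} In terms of $T$, the map $\sigma$ of \eqref{gens} is
\[
t\longmapsto(-1)^{v_2+v_3}\,s(\bar t).
\]
The fan is $s$-invariant, so $\sigma$ extends to an antiholomorphic involution of $X$ with $\sigma^*\Omega=\bar\Omega$. Order the vertices of $\delta$ as $(w_0,w_1,w_2,w_3)=(v_0,c,v_2,c')$. Then $s(w_j)=w_{j+2}$, and
\[
(w_2+w_3)-(v_2+v_3)=n(e_0-e_3)\in2N .
\]
Therefore $\sigma$ is given by the formula \eqref{gens} in the chart of $\delta$ as well. The product $z_0z_1z_2z_3$ is the same character of $T$ in both charts. By \eqref{detdelta}, we thus have $\Omega=\frac4m\,dz_0\wedge\dots\wedge dz_3$ in the chart of $\delta$.

The singular point is the only fixed point of $\sigma$. Indeed, near a smooth fixed point the fixed set would be a totally real submanifold of real dimension four. Such a submanifold is not contained in the complex hypersurface $X\setminus T$. But $\sigma$ has no fixed point in $T$, by Lemma~\ref{groups}~a).

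\emph{The metric.} Normalize the convex function of the triangulation to vanish at the $v_j$. It then defines a relatively ample divisor supported on the exceptional set. The corresponding line bundle has a metric whose curvature $\vartheta$ is an orbifold K\"ahler form on $\{r\leq2\}$ and vanishes on $\{r\geq3\}$. Let $f$ be a smooth convex function with $f=0$ on $[0,1]$, $f'>0$ on $(1,\infty)$ and $f'=1$ on $[9,\infty)$. For small $\epsilon>0$,
\[
\omega_1=\epsilon\vartheta+\frac i2\partial\bar\partial f(r^2)
\]
is a K\"ahler form equal to $\omega_0$ outside a compact set. By averaging, we may assume that it is invariant under the compact torus in $T$ and that $\sigma^*\omega_1=-\omega_1$. By the uniqueness in Theorem~\ref{calabi}, the Ricci-flat form $\omega$ has the same symmetries. So $\Phi=\frac12\omega^2+\re\Omega$ descends to $Y_k=X/\sigma$, which is ALE of order $8$ with group $\Gamma_k$.

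At the origin of the chart of $\delta$, the symmetries give $\omega=\frac i2\sum\lambda_jdz_j\wedge d\bar z_j$ with $\lambda_j=\lambda_{j+2}>0$. Replacing $z_j$ by $\sqrt{\lambda_j}\,z_j$ does not change the formulas for $I$ and $\sigma$. In the new coordinates $\omega=\omega_0$ at the origin, and $\Omega$ is a positive multiple of $\Omega_0$. The equation $\omega^4=\frac32\Omega\wedge\bar\Omega$ shows that the multiple is one. This proves a).

\emph{The topology.} The regular part $X^*$ of $X$ is simply connected, because any unimodular tetrahedron gives a Zariski open subset $\C^4\subset X^*$. The double cover $X^*\to Y_k^*$ restricts on the links to $S^7/\langle I\rangle\to S^7/\Gamma_1$. This proves b).

The Euler characteristic of $X^*$ is the number of unimodular tetrahedra, which is $m-4$. The space $H^2(X^*;\Q)=H^2(X;\Q)$ has a basis given by the classes of the compact toric divisors $D_x$, where $x\neq o$ is a lattice point with non-negative coordinates. Since $\sigma$ is antiholomorphic, $\sigma^*[D_x]=-[D_{x'}]$. Thus $b_2(Y_k^*)$ is the number of pairs $\{x,x'\}$ with $x\neq x'$, namely
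\[
\frac12\left(\binom{n+3}3-\Big(\frac n2+1\Big)\right)=\frac{(k^2-1)(k+3)}{12}.\qedhere
\]
\end{proof}

\section{Torsion-free $Spin(7)$-structures on complete manifolds}

The next result adapts the argument of \cite{J96} to non-compact manifolds. We say that a smooth $Spin(7)$-structure $\Phi$ on $M$ has \emph{geometry bounded by $B$} if every point is the center of a chart, defined on the unit ball of $\R^8$, in which
\[
B^{-1}g_0\leq g\leq Bg_0,\qquad \|\Phi\|_{C^3}\leq B .
\]
Here $g_0$ is the Euclidean metric. For a form $\alpha$ on $M$ we put
\[
\|\alpha\|=\|\alpha\|_{L^2(M)}+\|\alpha\|_{C^{1,1/2}(M)} .
\]

\begin{thrm}\label{perturb}
For every $B$ there are $\epsilon,C>0$ with the following property. Let $\Phi$ be a $Spin(7)$-structure on $M$ with geometry bounded by $B$, and let $\varphi$ be a smooth four form with $d(\Phi+\varphi)=0$ and $\|\varphi\|\leq\epsilon$. Then:
\begin{itemize}
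\item[a)] There is a smooth section $\eta$ of $\Lambda^4_-$ with $\|\eta\|\leq C\|\varphi\|$ such that $\Theta(\eta)$ is torsion-free.
\item[b)] If $\varphi$ has compact support and $\Phi$ is ALE of order at least $4$ outside a compact set, then $\Theta(\eta)$ is ALE of order $4$ with the same group.
\end{itemize}
\end{thrm}
\begin{proof}
Let $\Pi$ be the orthogonal projection of $L^2(\Lambda^4)$ onto the closure of $d^*C_c^\infty(\Lambda^5)$. For $\alpha\in L^2$, the form $\alpha-\Pi\alpha$ is weakly closed. So is $*\Pi\alpha$, which is an $L^2$-limit of exact forms. Hence the linear operator $\mathcal G\alpha=\Pi\alpha-*\Pi\alpha$ satisfies
\begin{equation}\label{green}
\mathcal G\alpha\in L^2(\Lambda^4_-),\qquad d\,\mathcal G\alpha=d\alpha,\qquad
\|\mathcal G\alpha\|_{L^2}\leq2\|\alpha\|_{L^2}.
\end{equation}
The restriction of $d$ to $\Lambda^4_-$ has injective symbol. Indeed, if $\eta$ is anti-self-dual and $\xi\wedge\eta=0$ for a covector $\xi\neq0$, then also $\xi\lrcorner\,\eta=0$, and so $\eta=0$. We may therefore apply interior Schauder estimates to \eqref{green} in each chart. They bound the $C^{1,1/2}$-norm of $\mathcal G\alpha$ on the ball of radius $\frac12$ by $\|\alpha\|_{C^{1,1/2}}+\|\mathcal G\alpha\|_{L^2}$. This gives
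\[
\|\mathcal G\alpha\|\leq C_1\|\alpha\|,
\]
where $C_1$ depends only on $B$. Since $F$ vanishes to second order, for $\|\eta_1\|,\|\eta_2\|\leq1$ we also have
\[
\|F(\eta_1)-F(\eta_2)\|\leq C_2\big(\|\eta_1\|+\|\eta_2\|\big)\|\eta_1-\eta_2\|,
\]
where $C_2$ depends only on $B$. If $\epsilon$ is small, then $\eta\mapsto\mathcal G(\varphi-F(\eta))$ is a contraction of the ball $\|\eta\|\leq2C_1\|\varphi\|$ in the Banach space of sections of $\Lambda^4_-$. Its fixed point satisfies $d\eta=d\varphi-dF(\eta)$. By \eqref{theta}, this means $d\Theta(\eta)=0$. For small $\eta$ this is a quasilinear first order system with smooth coefficients and injective symbol, so $\eta$ is smooth. This proves a).

In the situation of b), the form $\Phi$ is parallel far out on the end. There the equation reads
\begin{equation}\label{quasi}
d\eta+A(\eta)\nabla\eta=0,\qquad |A(\eta)|\leq C|\eta|,
\end{equation}
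with $A$ smooth. Moreover $|\eta|\to0$ at infinity, because $\eta$ lies in $L^2$ and is bounded in $C^1$. Take a point at a large radius $r$, lift $\eta$ to the Euclidean ball of radius $r/2$ around it, and rescale this ball to unit size. Then \eqref{quasi} is a linear system for $\eta$ whose coefficients are uniformly close to those of the flat operator $d$ on $\Lambda^4_-$. Interior $W^{1,p}$ estimates with $p>8$ bound a H\"older norm of $\eta$ by its $L^2$-norm. Schauder estimates then bound all derivatives in the same way. Scaling back, we find
\[
|\partial^l\eta|\leq C_l\,r^{-4-l}\,\|\eta\|_{L^2(M)},
\]
and b) follows.
\end{proof}

\section{ALE metrics with holonomy $Spin(7)$}

\subsection{Construction of the metrics}
We now resolve the singular point of $Y_k$ by a copy of $Y_1$ which has been turned by the map $h$ of Lemma~\ref{twist}.

\begin{thrm}\label{main}
For every odd $k\geq3$ there is a simply connected eight-manifold $M_k$ with a complete torsion-free $Spin(7)$-structure such that:
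\begin{itemize}
\item[a)] $M_k$ is ALE with group $\Gamma_k$. Thus it is asymptotic to the flat cone over the qc Einstein manifold $S^7/\Gamma_k$, and $|\Gamma_k|=2(1+k+k^2+k^3)$.
\item[b)] The holonomy group of $M_k$ is equal to $Spin(7)$. In particular, the metric is Ricci-flat and is not locally K\"ahler.
\item[c)] $\chi(M_k)=\frac12(1+k+k^2+k^3)$ and $b_2(M_k)=\frac1{12}(k^2-1)(k+3)$. In particular, no two of the manifolds $M_k$ are homotopy equivalent.
\end{itemize}
\end{thrm}
\begin{proof}
Fix $k$. Let $\rho$ be large and put $R=\rho^9$. The constants below do not depend on $\rho$.

By Theorem~\ref{orbifold}~a) and the Poincar\'e lemma, near the singular point of $Y_k$ we can write $\Phi=\Phi_0+d\beta$, where $\beta$ is smooth, $\Gamma_1$-invariant and $O(r^2)$. Multiply all lengths in $Y_k$, and the coordinates of the chart, by $R$. The rescaled structure is $\Phi_0+d\beta_{\rm out}$, with
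\begin{equation}\label{outer}
|\partial^l\beta_{\rm out}|\leq C_lR^{-1}r^{2-l}\qquad\text{for }r\leq r_1R,
\end{equation}
where $r_1>0$ is fixed.

By Lemma~\ref{twist}, the map $h$ induces an automorphism of $\R^8/\Gamma_1$ which preserves $\Phi_0$ and $r$. Compose the coordinates on the end of $Y_1$ with $h$. In the new coordinates, \eqref{tail} shows that the structure of $Y_1$ is $\Phi_0+d\beta_{\rm in}$, with
\begin{equation}\label{inner}
|\partial^l\beta_{\rm in}|\leq C_lr^{-7-l}.
\end{equation}

Remove $\{r\geq3\rho\}$ from $Y_1$, and remove the neighborhood $\{r\leq\rho/2\}$ of the singular point from the rescaled $Y_k$. Let $M_k$ be obtained by identifying the two copies of $\{\rho/2<r<3\rho\}/\Gamma_1$. Choose a smooth function $\psi$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. The form
\[
\Xi=\Phi_0+d\Big(\psi(r/\rho)\,\beta_{\rm in}+\big(1-\psi(r/\rho)\big)\beta_{\rm out}\Big)
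\]
on the neck extends, by the two given structures, to a closed four form $\Xi$ on $M_k$. By \eqref{outer} and \eqref{inner},
\[
|\partial^l(\Xi-\Phi_0)|\leq C_l\rho^{-8-l}\qquad\text{on }\{\rho\leq r\leq2\rho\}.
\]
On this annulus let $\Phi_\rho$ be the pointwise nearest point projection of $\Xi$ to the orbit $GL(8,\R)\cdot\Phi_0$. Elsewhere put $\Phi_\rho=\Xi$. The projection is smooth near $\Phi_0$, is $Spin(7)$-equivariant, and fixes the orbit. So $\Phi_\rho$ is a smooth $Spin(7)$-structure on $M_k$.

The form $\varphi=\Xi-\Phi_\rho$ is supported in the annulus and satisfies $|\partial^l\varphi|\leq C_l\rho^{-8-l}$. The annulus has volume $O(\rho^8)$. Hence
\[
d(\Phi_\rho+\varphi)=0,\qquad \|\varphi\|\leq C\rho^{-4}.
\]
The geometry of $\Phi_\rho$ is bounded independently of $\rho$. For $r\leq\rho$ the structure is that of the fixed ALE manifold $Y_1$. For $\rho\leq r\leq r_1R$, unit balls embed in $\R^8/\Gamma_1$, and the estimates above give uniform bounds if $r_1$ is small. The rest of $M_k$ is a fixed region of $Y_k$, at positive distance from the singular point, enlarged by the factor $R$.

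For large $\rho$, Theorem~\ref{perturb} now gives a torsion-free $Spin(7)$-structure on $M_k$ which is ALE with group $\Gamma_k$. Together with Lemma~\ref{groups}~c), this proves a).

The two pieces of $M_k$ are homotopy equivalent to $Y_1$ and $Y_k^*$, and the neck has fundamental group $\Gamma_1$. This group maps onto the fundamental group of each piece. For $Y_k^*$ the kernel is $\langle I\rangle$, by Theorem~\ref{orbifold}~b). For $Y_1$ the kernel is $h\langle I\rangle h^{-1}=\langle K\rangle$, by Subsection~\ref{ex0} and Lemma~\ref{twist}. Van Kampen's theorem gives
\[
\pi_1(M_k)=\Gamma_1/\langle I,K\rangle=1 .
\]
Lemma~\ref{criterion} and Lemma~\ref{groups}~b) show that the holonomy group is $Spin(7)$. A Ricci-flat metric is real analytic, so its local holonomy group is also $Spin(7)$, and this group fixes no two form. This proves b).

Finally, the neck is homotopy equivalent to the rational homology sphere $S^7/\Gamma_1$. So $\chi$ and $b_2$ of $M_k$ are the sums of the corresponding numbers for $Y_1$ and $Y_k^*$, and c) follows from Subsection~\ref{ex0} and Theorem~\ref{orbifold}~c).
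\end{proof}

\begin{rmrk}
The first example $M_3$ has $\chi=20$ and $b_2=4$. Its group at infinity has order $80$ and is generated by $\sigma$ and the cyclic group of order $40$ with weights $(27,9,3,1)$.
\end{rmrk}

\begin{rmrk}
The proof gives ALE order $4$. By the general theory of Ricci-flat ALE metrics \cite{CT,KS}, the metrics have order $8$ in suitable coordinates.
\end{rmrk}

\subsection{The holonomy groups of Ricci-flat ALE manifolds}
Theorem~\ref{main} supplies the last case of the following classification.

\begin{cor}\label{list}
Apart from the full special orthogonal groups, the groups which occur as the holonomy group of a simply connected non-flat Ricci-flat ALE manifold are precisely $SU(d)$, $d\geq2$, and $Spin(7)$.
\end{cor}
\begin{proof}
The groups $SU(d)$ occur by \cite{Cal}, and $Spin(7)$ occurs by Theorem~\ref{main}. Conversely, let $M$ be such a manifold, with group $\Gamma$ at infinity. If $M$ were a Riemannian product, both factors would be non-compact by the Euclidean volume growth. The decay of the curvature would then make both factors flat. So $M$ is irreducible, and by Berger's theorem we only have to exclude $G_2$ and $Sp(d)$, $d\geq2$.

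The Bishop-Gromov theorem gives $\Gamma\neq1$. Since $\Gamma$ preserves the orientation and acts freely on the sphere, the dimension of $M$ is even. This excludes $G_2$.

Suppose that the holonomy is $Sp(d)$ with $d\geq2$, so that $\Gamma\subset Sp(d)$. An ALE K\"ahler manifold of complex dimension at least three is a resolution of the quotient singularity defined by its group at infinity \cite{HRS}. Thus $M$ is a holomorphic symplectic resolution of $\C^{2d}/\Gamma$. By \cite{Ver}, the existence of such a resolution forces $\Gamma$ to be generated by elements whose fixed space has complex codimension two. This contradicts the freeness of the action on the sphere.
\end{proof}

\end{document}
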